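\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi*}{Definition}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\hG}{\widehat G}
\newcommand{\Lb}{\overline L}
\newcommand{\RG}{\mathrm R\Gamma}
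\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Std}{Std}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator*{\colim}{colim}

\title[Excursion operators and the plectic conjecture]{Global excursion operators and the plectic conjecture for orthogonal and unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct global excursion operators on the integral \'etale cohomology complex of compact Shimura varieties attached to odd special orthogonal groups and to unitary groups of any signature. Eisenstein and endoscopic Hecke eigensystems are allowed. When there are several indefinite places we impose a splitting condition on the residual Galois representation. It is automatic if, for example, the totally real field has degree prime to $\ell$ and a prime of hyperspecial level is totally and tamely ramified in it. As applications, we express the complex as the cohomology of a sheaf on the stack of global Langlands parameters, and we extend the Galois action to the full plectic group of Nekov\'a\v r and Scholl, including the permutations of the infinite places.
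\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sh_K$ be a Shimura variety with reflex field $E$, and let $V_\mu$ be the representation of the dual group attached to its Hodge cocharacter. Langlands and Kottwitz predicted that the Galois representations in its cohomology are built from $V_\mu\circ\rho$, where $\rho$ runs through global Langlands parameters. Trace formulas can only see this prediction after semisimplification and with $\ell$ inverted. Over function fields much more is known. By the work of Drinfeld, V.~Lafforgue and Zhu \cite{Laf18,LZ18}, endomorphisms of $V_\mu\circ\rho$ that depend algebraically on $\rho$ act on the cohomology of shtukas. This leads to a description of that cohomology by a sheaf on the stack of Langlands parameters. Zhu \cite[\S4]{Zhu} conjectured a similar description for Shimura varieties; see also \cite[\S9]{EGH}. The construction over function fields moves and collides the legs of a shtuka, and these operations have no known counterpart over a number field.

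We construct such an action in the following setting. Let $F$ be a totally real field, and let $G$ be an anisotropic group over $F$ of one of two types.
\begin{itemize}
\item[\textbf{O}] $G$ is the special orthogonal group of a quadratic space of dimension $2n+1\ge3$, of signature $(2n-1,2)$ or $(2n+1,0)$ at each real place. Put $F_0=\Q$, $F_1=F$ and $\hG=\GSp_{2n}$.
\item[\textbf{U}] $G$ is the unitary group of a Hermitian space of dimension $n\ge2$ over $F_1=FF_0$, where $F_0$ is imaginary quadratic. The signatures $(n-a_\sigma,a_\sigma)$ are arbitrary. Put $\hG=\GL_n$.
\end{itemize}
We index the real places by $\Phi=\Hom_{F_0}(F_1,\overline\Q)$. The places where the space is not positive definite are called \emph{legs}, and they form a set $\Sigma\subset\Phi$. Then $V_\mu=\bigotimes_{\sigma\in\Sigma}V_\sigma$, where $V_\sigma=\Std$ in Case O and $V_\sigma=\wedge^{a_\sigma}\Std$ in Case U. The group $\hG$ acts diagonally on $V_\mu$.

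Let $\Gamma=\Gal_{F_1}$, and let $\cO$ be an $\ell$-adic coefficient ring with uniformizer $\varpi$. The \emph{excursion algebra} of $V_\mu$ is
\[
\cA=\colim_{\mathrm F_k\to\Gamma}\bigl(\cO[\hG^k]\otimes\End V_\mu\bigr)^{\hG},
\]
where the colimit runs over homomorphisms from finitely generated free groups to $\Gamma$. There is a natural homomorphism $\Gal_E\to\cA^\times$; see \S\ref{ss:exc}. In general $\cA$ is not generated by Galois elements and traces. For example, it contains the permutations of legs of equal signature.

For $\sigma\in\Phi$, choose $s_\sigma\in\Gal_{F_0}$ restricting to $\sigma$.

\begin{defi*}
A semisimple representation $\bar\rho$ of $\Gamma$ over $\overline\F_\ell$ is \textbf{linked} if for any two distinct legs $\sigma,\sigma'$ there is $g\in\Gal_{F_0}$ such that the $g$-orbit of $\sigma$ contains $\sigma'$, the length $f$ of this orbit is prime to $\ell$, and $\bar\rho(s_\sigma^{-1}g^fs_\sigma)$ is a scalar.
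\end{defi*}

Let $\Sh_K$ be the Shimura variety for $\Res_{F/\Q}G$ of neat level $K=\prod_pK_p$. Let $W$ be a finite free $\cO$-module with a continuous action of $K_\ell$, for instance a lattice in an algebraic representation. Let $\TT$ be the spherical Hecke algebra of \S\ref{ss:groups}.

\begin{mainthm}\label{thmA}
Suppose that $\ell$ is odd, that $G$ splits at some place above $\ell$, and that $\ell>n$ in Case U. Let $\fm\subset\TT$ be a maximal ideal in the support of $\RG(\Sh_K,W)$, with associated residual representation $\bar\rho_\fm$. If $\bar\rho_\fm$ is linked, then the tower of complexes of smooth $\Gal_E$-modules
\[
\RG(\Sh_{K,\overline\Q},W/\varpi^m)_\fm,\qquad m\ge1,
\]
lifts to a tower in the bounded derived category of smooth $\cA$-modules. On cohomology, the coefficients of the characteristic polynomial of Frobenius at a good place act by the corresponding Hecke operators.

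Moreover, $\bar\rho_\fm$ is linked for every $\fm$ in each of the following cases.
\begin{enumerate}
\item There is only one leg.
\item $\ell\nmid[F:\Q]$, and some prime $p_0\ne\ell$, at which $K$ is hyperspecial and $F_0$ is unramified, is totally and tamely ramified in $F$.
\end{enumerate}
\end{mainthm}

\begin{rem*}\leavevmode
\begin{enumerate}
\item We do not assume that $\bar\rho_\fm$ is irreducible or generic, so the complex may have torsion and may live in many degrees. For $\ell>[F:\Q]$, two further examples of linked representations are the sums of powers of the cyclotomic character when $\ell$ is unramified in $F_1$, and, when $F/\Q$ is Galois, those $\bar\rho$ whose projective images and their $\Gal_{F_0}$-conjugates cut out linearly disjoint extensions of $F_1$.
\item Boston, Lenstra and Ribet \cite{BLR91} and Nekov\'a\v r \cite{Nek18} deduced from congruence relations that Hecke eigenspaces are isotypic when the Galois image is large. We use Nekov\'a\v r's argument in Lemma~\ref{lm:isotypic}. The new content of Theorem~\ref{thmA} lies at the points where $V_\mu\circ\rho$ is reducible. There the Galois action does not determine the operators.
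\item The local analogue, with $\Gamma$ replaced by a Weil group at $p\ne\ell$, follows from the spectral action of Fargues and Scholze \cite{FS} and the Igusa stacks of Daniels, van Hoften, Kim and Zhang \cite{DHKZ,DHKZ2}. It is our main geometric input. We also use Peng's comparison \cite{Pen25} of the Fargues--Scholze correspondence with the classical one.
\item Like \cite{Pen25} and \cite{DHKZ2}, we use the endoscopic classification of automorphic representations of classical groups. We therefore inherit its dependence on the twisted weighted fundamental lemma; see \cite{Shi24}.
\end{enumerate}
\end{rem*}

Theorem~\ref{thmA} is proved in \S\ref{s:proof}. It has the following geometric form. Let $\mathfrak X$ be the derived stack of homomorphisms $\Gamma\to\hG$, and let $\cV_\mu$ be the vector bundle on $\mathfrak X$ attached to $V_\mu$. Sheaves on $\mathfrak X$ are understood in the ind-perfect sense recalled in \S\ref{ss:sheaf}.

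\begin{mainthm}\label{thmB}
Under the assumptions of \textup{Theorem~\ref{thmA}}, there are a sheaf $\mathfrak A$ on $\mathfrak X$ and a $\Gal_E$-equivariant isomorphism
\[
\RG(\Sh_{K,\overline\Q},W)_\fm\cong\RG(\mathfrak X,\mathfrak A\otimes\cV_\mu).
\]
\end{mainthm}

This is the existence part of Zhu's conjecture, taken over $F_1$ in Case U. The conjecture also identifies $\mathfrak A$ in terms of local coherent sheaves. We do not prove that identification.

\subsection{The plectic conjecture}

The plectic Galois group $\mathrm{Aut}_F(F\otimes\overline\Q)\cong\Gal_F\wr\,\mathrm{Sym}_{[F:\Q]}$ contains $\Gal_\Q$. Let $\Gal_E^{\rm pl}$ be the stabilizer in it of the conjugacy class of Hodge cocharacters. Nekov\'a\v r and Scholl \cite[Conjecture~6.1]{NS16} conjectured that the action of $\Gal_E$ on the cohomology complex extends to $\Gal_E^{\rm pl}$.

\begin{mainthm}\label{thmC}
Under the assumptions of \textup{Theorem~\ref{thmA}}, the tower $\RG(\Sh_{K,\overline\Q},W/\varpi^m)_\fm$ lifts to the bounded derived category of smooth $\cO[\Gal_E^{\rm pl}]$-modules. In particular, in case \textup{(2)} of that theorem the plectic conjecture holds for the whole complex $\RG(\Sh_{K,\overline\Q},W)$, with integral coefficients.
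\end{mainthm}

\begin{rem*}
Local forms of the conjecture were proved by Li-Huerta \cite{LH} for the basic locus, and in \cite{DHKZ2} at primes that split completely in $F$. The closest global result is that of Jiang and Pan \cite{JP26}, who construct an action of the plectic Lie algebra on the completed cohomology of Hilbert modular varieties. We also work with completed cohomology. We expect Theorems~\ref{thmA}--\ref{thmC} to hold without the linking condition, but we have not been able to remove it. It is used only in Proposition~\ref{prop:casimir}.
\end{rem*}

Theorems~\ref{thmB} and~\ref{thmC} are proved in \S\ref{s:appl}.

\subsection{An overview of the proof}

Let $P$ be the torsion-free quotient of the completed homology in the middle degree. In \S\ref{s:completed} we show that almost all Hecke eigensystems in $P$ have maximal monodromy. On their eigenspaces the Galois action generates $\End(V_\mu)$, so $\cA$ acts there. The problem is to bound the denominators of these operators.

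The local excursion operators at a prime $p$ are integral. On an eigenspace, however, they are only known to be conjugate to the global operators, by an unknown automorphism commuting with Frobenius. This suffices for operators that act on one leg. To connect different legs, we take primes $p$ at which they lie over the same place of $F$, and we consider the local Casimir operator. We choose $p$ so that Frobenius approaches a central element from one direction on a given finite set of eigenspaces, and from another direction on more and more of the remaining ones. A limit of the local Casimir operators then commutes with two maximal tori, hence with $\hG$. This forces it to be the global Casimir operator. It follows that a fixed power of the discriminant of any $\gamma\in\Gamma$ clears all denominators (Theorem~\ref{thm:denominators}).

It remains to pass from $P$ to the complex. We twist by families of tame characters at auxiliary primes of Taylor--Wiles type. Away from the trivial character, the discriminant of inertia is invertible and the cohomology is concentrated in the middle degree (\S\ref{s:vanishing}). With many primes, the trivial character has large codimension, so a \v Cech complex on its complement recovers the cohomology in all degrees (\S\ref{s:proof}).

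\subsection{Notation and conventions}

\begin{itemize}
\item Number fields lie in $\overline\Q\subset\mathbb C$, and $\Gal_M=\Gal(\overline\Q/M)$. We write $\widetilde F$ for the Galois closure of $F_1$, and $\chi_{\rm cyc}$ for the $\ell$-adic cyclotomic character.
\item $\ell$ satisfies the assumptions of Theorem~\ref{thmA}. The ring $\cO$ is the ring of integers of a finite extension $L/\Q_\ell$ containing $\Q_{\ell^2}$, so every unit of $\Z_\ell$ has a square root in $\cO$. We fix $\Lb\cong\mathbb C$.
\item $N=\dim\Std$, and $\hG_{\ad}$ is the adjoint group of $\hG$.
\item Cohomology of Shimura varieties is taken over $\overline\Q$. Galois and Hecke operators act on the left on cohomology and on the right on homology.
\end{itemize}

\section{Shimura varieties and excursion algebras}

\subsection{The groups}\label{ss:groups}

We give $\Res_{F/\Q}G$ the Shimura datum whose inverse Hodge cocharacter has component $(1,0,\dots,0)$ in Case O, and $(1^{a_\sigma},0^{n-a_\sigma})$ in Case U, at each $\sigma\in\Sigma$. The other components are trivial. This datum is of abelian type. Its reflex field $E$ contains $F_0$, and $\Gal_E$ is the stabilizer of the family $(V_\sigma)_{\sigma\in\Sigma}$. The varieties $\Sh_K$ are smooth and projective of some dimension $d$, which we assume to be positive.

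A prime $p\ne\ell$ is \emph{good} for $K$ if it is unramified in $F_1$ and split in $F_0$, the group $G$ splits at every place above $p$, and $K_p$ is hyperspecial. We also discard the finite set of primes, depending only on $G$, that are excluded in \cite{Shi24}. The $\cO$-algebra $\TT$ is the tensor product of the spherical Hecke algebras at the good primes.

\subsection{The excursion algebra}\label{ss:exc}

For $\gamma\in\Gamma$ and $\sigma\in\Sigma$, let $\gamma^{(\sigma)}\in\cA^\times$ be the action of $\gamma$ on the factor $V_\sigma$. In Case U we multiply it by $\chi_{\rm cyc}(\gamma)^{a_\sigma(a_\sigma-1)/2}$. Let $\partial_\sigma(\gamma)\in\cA$ be the action of the matrix $\Std(\gamma)$ on $V_\sigma$ as a derivation of the exterior algebra, and extend $\partial_\sigma$ linearly to the group algebra.

Let $\mathfrak S$ be the group of permutations of $\Sigma$ that preserve $\sigma\mapsto V_\sigma$. Permuting the tensor factors, we obtain a homomorphism
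\[
\Pi:=\Gamma^\Sigma\rtimes\mathfrak S\longrightarrow\cA^\times .
\]
The relations $gs_\sigma=s_{g\sigma}g_\sigma$, with $g_\sigma\in\Gamma$, define a homomorphism $\Gal_E\to\Pi$. An $\cA$-module is \emph{smooth} if each of its elements is killed by a power of $\varpi$ and fixed by an open subgroup of $\Pi$. Every $\rho:\Gamma\to\hG(\Lb)$ makes $V_\mu\otimes\Lb$ into an $\cA$-module $V_\mu(\rho)$. The underlying representation of $\Gal_E$ is the one predicted by Langlands and Kottwitz.

For distinct legs $\sigma,\sigma'$, let $\Omega_{\sigma\sigma'}\in\End_{\hG}(V_\sigma\otimes V_{\sigma'})$ be the split Casimir operator. In Case U it is $\sum_{i,j}E_{ij}\otimes E_{ji}$. In Case O, for a symplectic basis $v_{\pm1},\dots,v_{\pm n}$, it is
\begin{equation}\label{eq:casimirO}
\sum_{i,j}\bigl(E_{ij}-\operatorname{sgn}(ij)E_{-j,-i}\bigr)\otimes E_{ji}.
\end{equation}
For a subset $\fo\subset\Phi$ put
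\[
V_\fo=\bigotimes_{\sigma\in\fo\cap\Sigma}V_\sigma,\qquad
\Delta_\fo(\gamma)=\prod_{\sigma\in\fo\cap\Sigma}\gamma^{(\sigma)},\qquad
\Omega_\fo=\sum_{\{\sigma,\sigma'\}\subset\fo\cap\Sigma}\Omega_{\sigma\sigma'} .
\]
Up to constants, $\Omega_\fo$ is the Casimir operator of the diagonal action on $V_\fo$. So it is a scalar on each $\hG$-isotypic component of $V_\fo\otimes\Lb$.

Let $\cA_0\subset\cA$ be the central subalgebra generated by the coefficients of the characteristic polynomials of elements of $\Gamma$, together with their similitude factors in Case O.

\begin{lm}\label{lm:FFT}
The $\cA_0$-module $\cA$ is spanned by the following elements.
\begin{itemize}
\item In Case O: the products $u\beta u'$, where $u,u'\in\Gamma^\Sigma$ and $\beta$ is a Brauer diagram on $\Sigma$.
\item In Case U: the operators $e\circ w\circ(\gamma_1\otimes\dots\otimes\gamma_b)\circ e$, where $b=\sum a_\sigma$, $w\in\mathrm{Sym}_b$, $\gamma_i\in\Gamma$, and $e$ is the antisymmetrizing projector from $\Std^{\otimes b}$ to $V_\mu$.
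\end{itemize}
\end{lm}

\begin{proof}
This is the first fundamental theorem of invariant theory. The invariants of tuples of matrices are generated by the coefficients of the characteristic polynomials of words in the matrices, and in their symplectic transposes in Case O; see \cite{Don92,Zub99}. Equivariant maps to $\End(\Std^{\otimes b})$ are the invariants that are multilinear in $b$ further matrices. One passes from matrices to $\GL_n$ by inverting determinants. One passes to the symplectic group by using that its ideal in $\cO[\GL_N]$ has a good filtration \cite{Zub99}. The projector $e$ is defined over $\cO$ because $\ell>n$.
\end{proof}

\subsection{Galois representations}

\begin{thm}\label{thm:galois}
Let $\pi$ be an automorphic representation contributing to $H^*(\Sh_K,\Lb)$. If its Arthur parameter is not generic, then at every good place $\mathfrak p$ two eigenvalues of its Satake parameter have ratio $\mathrm N\mathfrak p$. If its Arthur parameter is generic, then $\pi$ is tempered at the good places, and there is a continuous semisimple $\rho_\pi:\Gamma\to\hG(\Lb)$ with the following property. At every finite place, including those above $\ell$, the semisimplified Weil--Deligne representation of $\rho_\pi$ is that of the classical parameter of $\pi$, twisted by $|\cdot|^{(1-N)/2}$.
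\end{thm}

For the transfer to $\GL_N$, see \cite{Shi24} and the multiplicity formula recalled in \cite[\S4.2]{Pen25}. For the Galois representations, their sign and local--global compatibility, see \cite[Theorem~2.1.1]{BLGGT}, \cite{BC11} and \cite{Car12,Car14}.

\subsection{Local excursion operators}

Let $p$ be good, and fix an embedding $\overline\Q\to\overline\Q_p$. By \cite[Theorem~IV]{DHKZ} and its extension to abelian type \cite[\S1.4]{DHKZ2}, there is a complex $\mathcal F$ on $\Bun_{\Res G}$, functorial in $K^p$ and in the coefficients, such that
\begin{equation}\label{eq:igusa}
\RG(\Sh_{K^p},\cO/\varpi^m)\cong i_1^*T_\mu\mathcal F[-d](-d/2).
\end{equation}
This is equivariant for $G(F\otimes\Q_p)$ and for the local Weil group of $E$. The pullback of $\mathcal F$ to the flag variety is $\mathrm R\pi_{{\rm HT}*}(\cO/\varpi^m)$.

Let $\Par_p$ be the stack of $L$-parameters of $(\Res G)_{\Q_p}$ over $\cO$, and let $\cV_{\mu,p}$ be the vector bundle attached to $V_\mu$. Since $G$ has connected center, $T_\mu$ is the spectral action of $\cV_{\mu,p}$ \cite[Theorem~X.0.1]{FS}. Taking $K_p$-invariants in \eqref{eq:igusa}, we obtain the following.

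\begin{prop}\label{prop:local}
The ring $\End(\cV_{\mu,p})$ acts on $H^i(\Sh_K,\cO/\varpi^m)$, compatibly with $m$, with change of $K^p$, and with Hecke operators. The tautological action of the Weil group gives the Galois action, up to the twist in \eqref{eq:igusa}. Functions on $\Par_p$ act through the Satake isomorphism.
\end{prop}

In particular, the Cayley--Hamilton theorem for $\cV_{\mu,p}$ gives the Eichler--Shimura relation.

\section{Completed homology}\label{s:completed}

In this section and the next, the level $K^\ell$ away from $\ell$ is fixed. Choose a place $v\mid\ell$ at which $G$ splits. Let $U_0\subset K_\ell$ be an open uniform subgroup that is a product over the places above $\ell$, and whose factor at $v$ is a principal congruence subgroup. Put
\[
U_j=U_0^{\ell^j},\qquad \iota_j=[U_0:U_j],\qquad \Lambda=\cO[[U_0]],\qquad H_j=H^d(\Sh_{K^\ell U_j},\Lb).
\]
The completed homology groups $\widetilde H_i=\varprojlim_jH_i(\Sh_{K^\ell U_j},\cO)$ are finitely generated over the Noetherian domain $\Lambda$. Let $P=P(K^\ell)$ be the quotient of $\widetilde H_d$ by its $\Lambda$-torsion submodule. The ring $\End_\Lambda(P)$ is compact.

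\subsection{Negligible sets}

We use three standard facts; see \cite{CE12,Har79}.
\begin{itemize}
\item If $M$ is a finitely generated $\Lambda$-module of rank $r$, then $\Hom_{U_j}(M,\Lb)$ agrees with $r$ copies of the regular representation of $U_0/U_j$, up to representations of dimension $o(\iota_j)$. The higher $U_j$-homology of $M$ has $\cO$-rank $o(\iota_j)$.
\item $\dim H_j$ is asymptotic to a positive multiple of $\iota_j$, and the other Betti numbers are $o(\iota_j)$.
\item $\widetilde H_i$ is $\Lambda$-torsion for $i\ne d$.
\end{itemize}
Consequently, the two maps
\begin{equation}\label{eq:approx}
H_j\longrightarrow\Hom_{U_j}(\widetilde H_d,\Lb)\longleftarrow\Hom_{U_j}(P,\Lb)
\end{equation}
have kernels and cokernels of dimension $o(\iota_j)$.

The algebra $\TT$ acts semisimply on $H_j$. We call a set of eigensystems \emph{negligible} if the sum of their eigenspaces in $H_j$ has dimension $o(\iota_j)$. By the limit multiplicity formula \cite{Shi12}, the Satake parameters at finitely many good places equidistribute for the Plancherel measure. Hence
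\begin{equation}\label{eq:zero}
\text{the zero set of a nonzero element of $\TT\otimes\Lb$ is negligible.}
\end{equation}
In particular, the eigensystems with nongeneric Arthur parameter are negligible.

Let $T$ be the inverse limit over $j$ of the images of $\TT$ on the generic parts of the $H_j$. The eigensystems $x:T\to\Lb$ occurring in some $H_j$ are the \emph{classical points}. They are countable in number, and $T$ embeds in the product of their residue fields. By Theorem~\ref{thm:galois} and \cite{Che14}, their representations $\rho_x$ glue to a continuous $N$-dimensional determinant of $\Gamma$ with values in $T$, unramified outside a finite set. Its coefficients generate $T$ topologically, and there are finitely many residual eigensystems. So $T$ is a finite product of complete Noetherian local rings.

For a classical point $x$, define the finite-dimensional space
\[
Y_{x,j}=\Hom_{U_j}(P,\Lb)[x].
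\]

\begin{lm}\label{lm:total}
Let $X$ be a set of classical points with negligible complement. Then the functionals in the spaces $Y_{x,j}$, for $x\in X$ and $j\ge0$, separate the elements of $P$.
\end{lm}

\begin{proof}
Their common kernel $P'$ is a $\Lambda$-submodule. By \eqref{eq:approx}, $P/P'$ has the same rank as $P$. Since $P$ is torsion-free, $P'=0$.
\end{proof}

By this lemma and the compactness of $\End_\Lambda(P)$, the action of $\TT$ on $P$ extends continuously to $T$.

\subsection{Monodromy}

Write $\rho_x^\sigma(h)=\rho_x(s_\sigma^{-1}hs_\sigma)$ for $h\in\Gal_{\widetilde F}$. A classical point $x$ is \emph{large} if
\[
(\rho_x^\sigma)_{\sigma\in\Phi}:\Gal_{\widetilde F}\longrightarrow\hG_{\ad}(\Lb)^\Phi
\]
has Zariski dense image. The next proof uses types at $\ell$, in the spirit of \cite{EP20}.

\begin{prop}\label{prop:large}
The classical points that are not large form a negligible set.
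\end{prop}

\begin{proof}
Fix an irreducible representation $R$ of $\hG_{\ad}$ on which no finite subgroup acts irreducibly; it exists by Jordan's theorem. By Goursat's lemma, $x$ is large if and only if $\ad\rho_x$ and $R\circ\rho_x$ are irreducible on $\Gal_{\widetilde F}$ and the $\ad\rho_x^\sigma$ are pairwise nonisomorphic. The characters of these representations are interpolated by $T[1/\ell]$. So these conditions define an open subset of $\operatorname{Spec}T[1/\ell]$.

Suppose that the proposition fails. Then some irreducible component $Z$ of the complement has a non-negligible set of classical points. Let $\eta$ be its generic point, and let $\rho_\eta$ be the associated semisimple representation over an algebraic closure of the residue field. We show that $\rho_\eta$ satisfies the open conditions, which is a contradiction.

By \eqref{eq:zero}, $\TT$ injects into the residue field of $\eta$. Thus the Satake parameters of $\rho_\eta$ at distinct good places are generic and algebraically independent. Each good Frobenius element therefore generates a Zariski dense subgroup of a torus of the same rank as $\hG$. By the Chebotarev density theorem, the monodromy group of $\rho_\eta$ is connected, with the same rank and weights as $\hG$. Frobenius elements at a prime split in $\widetilde F$ show that the conjugates of $\ad\rho_\eta$ are distinct. It now suffices to prove that $\rho_\eta$ is irreducible. Indeed, the monodromy group is then $\GL_n$ in Case U, and $\GSp_{2n}$ or $\mathrm{GSO}_{2n}$ in Case O. The last group is excluded because the similitude character occurs in $\wedge^2\rho_x$ at all classical points, and hence in $\wedge^2\rho_\eta$.

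By \eqref{eq:approx}, $P/P\eta$ has positive rank. The groups $U_{j-1}/U_j$ have a fixed order. So for large $j$, every character of $U_{j-1}/U_j$ occurs in the part of $H_j$ supported on $Z$. Let $k_v$ be the residue field at $v$. The characters of the last congruence layer at $v$ are parametrized by $\xi\in\mathfrak g^*(k_v)$. Thus for every $\xi$ there is a classical point of $Z$ coming from some $\pi$ for which $\pi_v$ contains $\xi$.

In Case U, take $\xi$ with irreducible characteristic polynomial. Then $\pi_v$ is supercuspidal \cite{Cy84}. So $\rho_\pi$ is irreducible by Theorem~\ref{thm:galois}, and hence so is $\rho_\eta$.

In Case O, we take $\xi$ regular semisimple and elliptic in a Levi subgroup $M=\GL_k\times\SO_{2(n-k)+1}$, where $k=n$ or $k=n-1$. We choose the $\GL_k$-component to have irreducible characteristic polynomial with nonzero trace. By \cite[Theorem~4.5]{MP96}, the Jacquet module of $\pi_v$ for $M$ contains $\xi$. So the cuspidal support of $\pi_v$ is a supercuspidal representation of $M$ containing $\xi$. By \cite[\S2.4]{Pen25}, the semisimplified parameter of $\pi_v$ is
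\[
\theta\oplus\theta^\vee\quad(k=n),\qquad\text{or}\qquad\theta\oplus\theta^\vee\oplus\tau\quad(k=n-1).
\]
Here $\tau$ is irreducible and self-dual of dimension $2$, and $\theta$ is irreducible of dimension $k$ and not self-dual (it is absent if $k=0$). In the second case, exactly one constituent of $\rho_\eta$ has a specialization containing $\tau$. That constituent is therefore self-dual up to the fixed cyclotomic twist. By the first case, such a constituent has dimension $2n$.
\end{proof}

\subsection{The Galois action at large points}

\begin{lm}\label{lm:isotypic}
If $x$ is large, then $V_\mu(\rho_x)$ is an irreducible representation of $\Gal_E$, and $Y_{x,j}$ is a direct sum of copies of it.
\end{lm}

\begin{proof}
We follow \cite{Nek18}. Write $V=V_\mu(\rho_x)$ and $Y=Y_{x,j}$. Let $M$ and $\widetilde M$ be the Zariski closures of $\Gal_E$ in $\GL(V)$ and $\GL(V)\times\GL(Y)$. Since $x$ is large, $V$ is an irreducible minuscule representation of $M^\circ$. By the Eichler--Shimura relation and density, each $g\in\widetilde M$ satisfies on $Y$ its characteristic polynomial on $V$.

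Hence the kernel $M'$ of $\widetilde M\to M$ is unipotent. The weights of $M^\circ$ on the semisimplification $Y^{\rm ss}$ are weights of $V$, so $Y^{\rm ss}$ is $V$-isotypic for $M^\circ$. Every irreducible $M^\circ$-constituent of $\End(Y^{\rm ss})$ then has a nonzero weight zero space. If $M'\ne1$, some $1\ne u\in M'$ therefore commutes with a maximal torus of $\widetilde M$. Choose $t$ in this torus with distinct eigenvalues on $V$. Then $tu$ satisfies a separable polynomial on $Y$, which is absurd. Thus $Y=V\otimes A$ for a representation $A$ of $M/M^\circ$.

Each component of $M$ contains an element that normalizes a Borel pair. Multiply it by a general value of the sum of the positive coroots. We get an element $g$ whose eigenvalue $\alpha$ on the highest weight line has the following property: for a root of unity $\zeta\ne1$, the number $\zeta\alpha$ is not an eigenvalue of $g$ on $V$. So $g$ acts trivially on $A$.
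\end{proof}

Hence $\cA$ acts on $Y_{x,j}$ for each large $x$, through $\End(V_\mu(\rho_x))$. Every Galois equivariant map between such spaces for the same $x$ is $\cA$-linear.

\section{Integrality of excursion operators}

An element $a\in T\otimes\cA$ is \emph{integral} if some element of $\End_\Lambda(P)$ induces $a$ on $Y_{x,j}$ for all large $x$ and all $j$. This endomorphism is unique by Lemma~\ref{lm:total}. The integral elements form a subalgebra, which contains $T$, $\cA_0$ and $\Gal_E$. By compactness, an element that is a limit of integral elements on every $Y_{x,j}$ is integral. We use the same terminology for a direct summand of $P$ cut out by an idempotent of $T$.

\subsection{Operators on one leg}

Let $\varphi\in\Gal_{F_0}$, and let $f$ be its order as a permutation of $\Phi$. For each orbit $\fo$ of $\varphi$ that meets $\Sigma$, choose a base point $\sigma\in\fo\cap\Sigma$ and put
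\[
\gamma_\fo=s_\sigma^{-1}\varphi^{\#\fo}s_\sigma\in\Gamma .
\]
Define $u\in\Gamma^\Sigma$ by $\varphi^is_\sigma=s_{\varphi^i\sigma}u_{\varphi^i\sigma}$ for $0\le i<\#\fo$. Its components at the base points are trivial. In $\Pi$ we have
\begin{equation}\label{eq:phi}
\varphi^f=u\cdot\prod_\fo\Delta_\fo(\gamma_\fo)^{f/\#\fo}\cdot u^{-1}.
\end{equation}

We say that $\varphi$ is \emph{in general position} at a large point $x$ if each $\rho_x(\gamma_\fo)$ is regular semisimple, with centralizer a maximal torus $S_\fo$, and the eigenvalues of $\varphi^f$ distinguish the weights of $\prod_\fo S_\fo$ on $V_\mu$. Since $x$ is large, this is an open dense condition on $\varphi$.

Now let $\varphi$ be a Frobenius element at a good prime $p$. The orbits correspond to the places of $F$ above $p$. By Shapiro's lemma, $\Par_p$ is the product of the stacks attached to these places, and $\cV_{\mu,p}$ is the external product of the bundles attached to the $V_\fo$. So $\End(\cV_{\mu,p})$ contains local versions of $\Omega_\fo$ and $\Delta_\fo(\gamma_\fo)$. If $\fo=\{\sigma\}$, it also contains a local version of $\partial_\sigma(\gamma_\fo)$. The normalizing twists are units of $\cO$. By Proposition~\ref{prop:local}, these local operators are elements of $\End_\Lambda(P)$ that commute with $T$.

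\begin{lm}\label{lm:conj}
Suppose that $\varphi$ is in general position at $x$. On $Y_{x,j}$, the local operators just listed are simultaneously conjugate to the global operators $uau^{-1}$, where $a$ runs through the corresponding elements of $\cA$. For $a=\Delta_\fo(\gamma_\fo)$, and for $a=\partial_\sigma(\gamma_\fo)$ when $\fo=\{\sigma\}$, the local operator equals $uau^{-1}$.
\end{lm}

\begin{proof}
At each place under consideration the parameter of $x$ is unramified, regular and tempered. So the fiber of the stack of parameters over its image in the coarse moduli space is the classifying stack of $S_\fo$. The local operators therefore act on $Y_{x,j}$ through the semisimple algebra
\[
B=\bigotimes_\fo\End(V_\fo\otimes\Lb)^{S_\fo}.
\]
A second action of $B$ is given by $b\mapsto ubu^{-1}\in\End(V_\mu(\rho_x))$. By \eqref{eq:phi} and Proposition~\ref{prop:local}, one and the same element of $B$ acts as $\varphi^f$ in both. By general position, this element generates the center of $B$. So the two actions agree on the center, and hence they are conjugate. The elements in the last assertion are central in $B$, because each $V_\sigma$ has one-dimensional weight spaces.
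\end{proof}

By the Chebotarev density theorem, every $\varphi\in\Gal_{F_0}$ is the limit of a sequence of good Frobenius elements that is eventually in general position at each large point. We call such a sequence an \emph{approximation} of $\varphi$.

\begin{prop}\label{prop:oneleg}
The elements $\gamma^{(\sigma)}$ and $\partial_\sigma(\gamma)$ are integral for all $\gamma\in\Gamma$ and $\sigma\in\Sigma$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lm:conj} to an approximation of $s_\sigma\gamma s_\sigma^{-1}$, which fixes $\sigma$. Then take a limit point of the local operators in $\End_\Lambda(P)$.
\end{proof}

\begin{lm}\label{lm:omega}
Let $\varphi\in\Gal_{F_0}$, and let $\fo$ be an orbit of $\varphi$ meeting $\Sigma$. There is $\Omega'\in\End_\Lambda(P)$, commuting with $T$, such that the following hold on every $Y_{x,j}$ with $x$ large.
\begin{enumerate}
\item $\Omega'$ satisfies the minimal polynomial of $\Omega_\fo$ on $V_\fo$.
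\item $\Omega'$ commutes with $\Delta_\fo(\gamma_\fo)$.
\item $\tr\bigl(\Omega'^{\,k}\Delta_\fo(\gamma_\fo)^i\bigr)=\tr\bigl(\Omega_\fo^k\Delta_\fo(\gamma_\fo)^i\bigr)$ for all $i,k\ge0$.
\end{enumerate}
\end{lm}

\begin{proof}
Take an approximation of $\varphi$. For each of its terms, consider $u^{-1}\Omega_\fo^{\rm loc}u$, where $\Omega_\fo^{\rm loc}$ is the local Casimir operator. This is an endomorphism of $P$ by Proposition~\ref{prop:oneleg}. By Lemma~\ref{lm:conj}, any limit point of these endomorphisms has the required properties.
\end{proof}

\subsection{The Casimir operator}

Fix a local factor of $T$ whose residual representation $\bar\rho$ is linked. For the rest of this section, we replace $T$ and $P$ by the corresponding factors.

\begin{prop}\label{prop:casimir}
Any two distinct legs lie in a subset $\fo\subset\Phi$ for which $\Omega_\fo$ is integral.
\end{prop}

\begin{proof}
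Let $\sigma,\sigma'$, $g$ and $f$ be as in the definition of a linked representation, and let $\fo$ be the $g$-orbit of $\sigma$. Replace $g$ by its prime-to-$\ell$ part in the procyclic group that it generates. This does not change its action on $\fo$. Put $\gamma_0=s_\sigma^{-1}g^fs_\sigma$. For each classical point $x$, the element $\rho_x(\gamma_0)$ has order prime to $\ell$, and all its eigenvalues are congruent. So it is a scalar.

\emph{Step 1: a group of directions.} Let $\Gamma_1\subset\Gal_{\widetilde F}$ be the common kernel of the conjugates $\bar\rho^{\,\tau}$, $\tau\in\Phi$. For $h\in\Gamma_1$ put $h_i=s_\sigma^{-1}g^{-i}hg^is_\sigma$. For a set $X$ of large points, let $\cN_X$ be the image of
\[
\Gamma_1\longrightarrow\prod_{x\in X}\hG_{\ad}(\Lb)^f,\qquad h\longmapsto\bigl(\rho_x(h_i)\bigr)_{x\in X,\ 0\le i<f}.
\]
This is a pro-$\ell$ group. Since $\rho_x(\gamma_0)$ is scalar, $g$ acts on it by the cyclic shift of the index $i$. Let $\cH_X\subset\prod_{x\in X}\hG_{\ad}(\Lb)$ be the group of fixed points. Write $\cH$ for this group when $X$ is the set of all large points.

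Since $\ell\nmid f$, the maps $\cH\to\cH_X$ are surjective. For a single point $x$, the Lie algebra of $\cN_x$ spans $(\Lie\hG_{\ad})^f$ over $\Lb$. Averaging over the shift shows that $\Lie\cH_x$ spans $\Lie\hG_{\ad}$. So every open subgroup of $\cH$ has Zariski dense image at $x$.

If $h\in\Gamma_1$ represents an element of $\cH$, then
\[
s_\sigma^{-1}(gh)^fs_\sigma=\gamma_0h_{f-1}\cdots h_1h_0
\]
maps to the $f$-th power of that element. Every element of $\cH$ is an $f$-th power. So Lemma~\ref{lm:omega}, applied to $\varphi=gh$, gives the following statement.
\begin{itemize}
\item[$(*)$] For every $t=(t_x)\in\cH$ there is an operator $\Omega'$ that satisfies (1)--(3) of Lemma~\ref{lm:omega} at each large $x$, with $\Delta_\fo(\gamma_\fo)$ replaced by the action on $V_\fo$ of any lift of $t_x$ to $\hG$.
\end{itemize}

We choose $t_1,t_2\in\cH$ such that, for every large $x$, each $t_{i,x}$ generates a Zariski dense subgroup of a maximal torus $S_{i,x}$, and these two tori generate $\hG_{\ad}$. This is possible by the Baire category theorem, since the pairs that fail lie in countably many closed nowhere dense subsets of $\cH^2$.

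\emph{Step 2: independent points.} Fix a finite set $X$ of large points. Call a large point $y$ \emph{independent} of $X$ if no $\ad\rho_y^\tau$, $\tau\in\Phi$, occurs in the representation $\Lie\cN_X\otimes\Lb$ of $\Gal_{\widetilde F}$. Fix a good prime that splits in $\widetilde F$. At the points that are not independent, the trace of Frobenius on some $\ad\rho_y^\tau$ lies in a fixed finite set. So these points are negligible by \eqref{eq:zero}.

Let $X'$ be a finite set of independent points. The Lie algebra of the image of $\Gamma_1$ in a single factor $\hG_{\ad}(\Lb)$ is simple over $\Q_\ell$, because it spans the simple Lie algebra $\Lie\hG_{\ad}$. So $\Lie\cN_{X'}$ is a product of some of these simple algebras. By independence, none of them is a Galois equivariant quotient of $\Lie\cN_X$. By Goursat's lemma, $\cN_{X\cup X'}$ is open in $\cN_X\times\cN_{X'}$. Hence the image of $\cH$ in $\cH_X\times\cH_{X'}$ is open, and it contains $(t_2^{\ell^a},t_1^{\ell^a})$ for some $a$.

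Apply $(*)$ to a preimage of this pair. We obtain $\Omega_{X,X'}\in\End_\Lambda(P)$, satisfying the minimal polynomial of $\Omega_\fo$, with two properties.
\begin{enumerate}
\item[(a)] For $y\in X'$, it commutes on $Y_{y,j}$ with the torus $S_{1,y}$ acting on $V_\fo$.
\item[(b)] For $x\in X$, it commutes on $Y_{x,j}$ with $S_{2,x}$. Each of its eigenspaces has the same $S_{2,x}$-character as the eigenspace of $\Omega_\fo$ with the same eigenvalue.
\end{enumerate}
Here tori in $\hG_{\ad}$ act through their preimages in $\hG$.

\emph{Step 3: two limits.} Let $X'$ exhaust the points independent of $X$, and let $\Omega_X$ be a limit point of the $\Omega_{X,X'}$. It satisfies (b), and it satisfies (a) at all independent points. Choose $\gamma_1\in\Gamma$ mapping to $t_1$. The operator $\Delta_\fo(\gamma_1)$ is integral by Proposition~\ref{prop:oneleg}. So $[\Omega_X,\Delta_\fo(\gamma_1)]$ is an endomorphism of $P$ that vanishes at all independent points. It is zero by Lemma~\ref{lm:total}.

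In particular, this commutator vanishes at every $x\in X$. Thus on $Y_{x,j}$ the operator $\Omega_X$ commutes with both $S_{1,x}$ and $S_{2,x}$, and hence with the action of $\hG$ on $V_\fo$. By (b), each of its eigenspaces is a $\hG$-submodule isomorphic to the corresponding eigenspace of $\Omega_\fo$. The latter is a sum of full isotypic components of $Y_{x,j}$, so the two eigenspaces coincide. Both operators are semisimple, and therefore $\Omega_X=\Omega_\fo$ on $Y_{x,j}$ for $x\in X$.

Finally, let $X$ exhaust the large points, and take a limit point of the $\Omega_X$.
\end{proof}

\subsection{A uniform bound on denominators}

For $\gamma\in\Gamma$, let $\alpha_1,\dots,\alpha_N$ be the roots of its characteristic polynomial over $T$, and put
\[
D(\gamma)=\prod_{i\ne j}(1-\alpha_i/\alpha_j)\in T .
\]

\begin{thm}\label{thm:denominators}
There is an integer $k$, depending only on $N$ and $\#\Sigma$, such that $D(\gamma)^ka$ is integral for all $\gamma\in\Gamma$ and all $a\in\cA$.
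\end{thm}

\begin{proof}
Fix $\gamma$ and put $D=D(\gamma)$. We extend scalars to the splitting algebra $T'$ of the characteristic polynomial of $\gamma$. In Case O we use the splitting algebra in which the roots are paired by the similitude factor. Since $T'$ is finite free over $T$, this does not affect integrality.

Call an element of $T'[1/D]\otimes\cA$ \emph{almost integral} if its product with a bounded power of $D$ agrees with an integral element at all points above large points where $D\ne0$. Here bounded means bounded in terms of $N$ and $\#\Sigma$. It suffices to show that the elements of Lemma~\ref{lm:FFT} are almost integral, since one more factor of $D$ takes care of the points where $D=0$.

Let $e_i\in T'[1/D][\Gamma]$ be the spectral projectors of $\gamma$. At each point choose an eigenbasis $(v_i)$, symplectic in Case O. It gives a basis $(v_\epsilon)$ of $V_\mu$, where $\epsilon=(\epsilon_\sigma)$ assigns a set of indices to each leg. Let $\wt(\epsilon)$ be the weight of $v_\epsilon$ for the diagonal action, and let $E_{\epsilon'\epsilon}$ be the matrix units. When $\wt(\epsilon)=\wt(\epsilon')$, the operator $E_{\epsilon'\epsilon}$ does not depend on the choice of eigenbasis. The projectors $E_{\epsilon\epsilon}$ are products of operators $\partial_\sigma(e_i)$. So they are almost integral by Proposition~\ref{prop:oneleg}.

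Suppose that $\epsilon$ and $\epsilon'$ differ at exactly two legs $\sigma,\sigma'$, and choose $\fo$ for these legs by Proposition~\ref{prop:casimir}. Then
\begin{equation}\label{eq:switch}
E_{\epsilon'\epsilon'}\,\Omega_{\sigma\sigma'}\,E_{\epsilon\epsilon}=E_{\epsilon'\epsilon'}\,\Omega_\fo\,E_{\epsilon\epsilon}
\end{equation}
is almost integral.

\emph{Case O.} If moreover $\wt(\epsilon)=\wt(\epsilon')$, then \eqref{eq:casimirO} shows that \eqref{eq:switch} equals $\pm E_{\epsilon'\epsilon}$ or $2E_{\epsilon'\epsilon}$. Since $\ell$ is odd, $E_{\epsilon'\epsilon}$ is almost integral. The transposition and the contraction of two legs are integer combinations of these operators and the projectors. They generate the Brauer algebra, so we are done by Proposition~\ref{prop:oneleg}.

\emph{Case U.} Regard $\epsilon$ as a matrix of zeros and ones, with row sums $a_\sigma$ and column sums $\wt(\epsilon)$. If $\epsilon'$ arises from $\epsilon$ by exchanging two indices between two legs, then \eqref{eq:switch} equals $\pm E_{\epsilon'\epsilon}$. Any two such matrices with the same row and column sums are connected by exchanges \cite{Rys57}. So $E_{\epsilon'\epsilon}$ is almost integral whenever $\wt(\epsilon)=\wt(\epsilon')$.

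An element $r\in e_iT'[\Gamma]e_j$ acts on $\Std$ as $c(r)E_{ij}$ for a scalar $c(r)$. Insert $1=\sum e_i$ on both sides of each $\gamma_l$ in Lemma~\ref{lm:FFT}. We are reduced to operators of the form
\[
y=c(r_1)\cdots c(r_b)\,E_{\epsilon'\epsilon},\qquad r_l\in e_{i_l}T'[\Gamma]e_{j_l},\qquad \wt(\epsilon')-\wt(\epsilon)=\sum_l(\mathbf e_{i_l}-\mathbf e_{j_l}),
\]
where $\mathbf e_i$ is the weight of $v_i$. We induct on $b$; the case $b=0$ was just treated.

If $i_l=j_l$ for some $l$, then $c(r_l)=\tr r_l$ can be removed. If $j_l=i_{l'}$ for some $l\ne l'$, replace the pair $r_l,r_{l'}$ by $r_lr_{l'}$. Each step costs a bounded power of $D$. Otherwise put $(i,j)=(i_1,j_1)$, $\lambda=\wt(\epsilon)$ and $\lambda'=\wt(\epsilon')$. Then $\lambda'_i>\lambda_i$ and $\lambda'_j<\lambda_j$.

If $\lambda_j>\lambda_i$, some $\epsilon_\sigma$ contains $j$ but not $i$. Then $y=\pm y'\,\partial_\sigma(r_1)E_{\epsilon\epsilon}$, where $y'$ has the same form as $y$ with the factor $c(r_1)$ omitted. If $\lambda_j\le\lambda_i$, then $\lambda'_i>\lambda'_j$, so some $\epsilon'_\sigma$ contains $i$ but not $j$. Then $y=\pm E_{\epsilon'\epsilon'}\partial_\sigma(r_1)\,y'$ for such a $y'$. This completes the induction.
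\end{proof}

Take $\gamma$ to be a good Frobenius element. Then $D(\gamma)$ is injective on $P$, by \eqref{eq:zero} and Lemma~\ref{lm:total}. So $\cA$ acts on $P[1/D(\gamma)]$, and we let $P^\sharp$ be the $\cA$-submodule generated by $P$. This module does not depend on $\gamma$.

\begin{cor}\label{cor:sharp}
The module $P^\sharp$ is finitely generated over $\Lambda$, the group $\Pi$ acts continuously on it, and $D(\gamma)^k$ kills $P^\sharp/P$ for every $\gamma\in\Gamma$. The maps between the modules $P(K^\ell)$ induced by change of level and by adelic translation extend to $\cA$-linear maps between the modules $P^\sharp(K^\ell)$.
\end{cor}

\begin{proof}
The first sentence follows from Theorem~\ref{thm:denominators} and Proposition~\ref{prop:oneleg}. The second can be checked on the spaces $Y_{x,j}$, where the maps are Galois equivariant and hence $\cA$-linear.
\end{proof}

\section{A vanishing result at auxiliary level}\label{s:vanishing}

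An \emph{auxiliary prime of depth $\nu\ge1$} is a good prime $q\equiv1\pmod{\ell^\nu}$ that splits completely in $F_1$. Let $I_q\subset K_q$ be an Iwahori subgroup. Let $C_q$ be the maximal $\ell$-quotient of its torus over $\F_q$, and put $J_q=\ker(I_q\to C_q)$. The group $J_q$ has pro-order prime to $\ell$.

Choose an element $\tau$ of the inertia group of $\Q_q$ whose image $\delta$ under local class field theory generates the $\ell$-Sylow subgroup of $\F_q^\times$. For $\fq\mid q$, the weights $\mathbf e_{\fq,1},\dots,\mathbf e_{\fq,N}$ of $\Std$ are cocharacters of the torus at $\fq$. Put
\[
z_q=\prod_{\fq\mid q}\ \prod_{i\ne j}\Bigl(1-\bigl[(\mathbf e_{\fq,i}-\mathbf e_{\fq,j})(\delta)\bigr]^{N!}\Bigr)\in\Z[C_q].
\]

In this section $c$ denotes positive integers that depend only on the Shimura datum. The next proof follows Koshikawa's method \cite{Kos21}. An annihilator at hyperspecial level is obtained by that method in \cite[\S2]{AHTW}.

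\begin{prop}\label{prop:vanish}
For all neat $K^q$, all $m$ and all $i\ne d$, the element $z_q^c$ kills $H^i(\Sh_{K^qJ_q},\cO/\varpi^m)$.
\end{prop}

\begin{proof}
The parameters whose restriction to inertia is residually unipotent form an open and closed substack of $\Par_q$. Let $z$ be the function that vanishes outside it and equals
\[
\prod_\fq\prod_{i\ne j}\bigl(1-(\zeta_{\fq,i}/\zeta_{\fq,j})^{N!}\bigr)
\]
on it, where the $\zeta_{\fq,i}$ are the eigenvalues of $\tau$ on $\Std$. The Bernstein center over $\cO$ embeds in the one over $\Lb$, so identities in it can be checked on irreducible $\Lb$-representations. By compatibility of Fargues--Scholze parameters with parabolic induction, $z$ acts on $J_q$-invariants as $z_q$.

Let $b$ be a non-ordinary Newton point of the Shimura variety. The group is split at $q$ and $\mu$ is minuscule, so $G_b$ is not quasisplit \cite[Corollary~4.2.4]{XZ17}. We claim that $z$ vanishes on every irreducible $\Lb$-representation of $G_b(\Q_q)$.

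Suppose that it does not vanish on one of them. Then for each $\fq$ the $\zeta_{\fq,i}$ are distinct roots of unity of $\ell$-power order, permuted by $\zeta\mapsto\zeta^q$. The orbit of such a $\zeta$ has length equal to the order of $\zeta^{q-1}$. So $(\zeta^q/\zeta)^{N!}=1$, which forces $\zeta^q=\zeta$. The Fargues--Scholze parameter is therefore a sum of characters with distinct restrictions to inertia. It is the semisimplification of the classical parameter, by \cite[Theorem~6.6.1]{HKW22} and \cite[Theorem~A]{Pen25}. So the classical parameter is trivial on $\mathrm{SL}_2$ and factors through the dual torus. Such a parameter is not relevant for $G_b$. This proves the claim.

By \cite[\S IX.7.1]{FS}, $z$ therefore kills the cohomology sheaves of $\mathcal F$ on each non-ordinary stratum. The number of strata and the amplitude of $\mathcal F$ are bounded. So $z^c$ kills the extension by zero of $\mathcal F$ from the open non-ordinary locus. Since $z$ commutes with $T_\mu$, it also kills the contribution of this extension to \eqref{eq:igusa}.

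The ordinary locus of the flag variety is the profinite set of its $\Q_q$-points. The Hodge--Tate period map is affinoid, with preimages of small affinoids coming from finite level \cite{HJ23}. So $\mathrm R^i\pi_{{\rm HT}*}=0$ for $i>d$, by Artin vanishing \cite[Theorem~7.3]{BM21}. By excision, $z^c$ kills $H^i(\Sh_{K^q},\cO/\varpi^m)$ for $i>d$. Taking $J_q$-invariants proves the proposition for $i>d$. Poincar\'e duality gives it for $i<d$, since $z_q$ is invariant under inversion on $C_q$.
\end{proof}

\begin{cor}\label{cor:compare}
Let $K'\subset K^\ell$ be an open normal subgroup that is a product over primes, with $K'_q$ the first congruence subgroup. Form $\widetilde H_d$ and $P$ at level $K'$. Let $W_1$ be a finite $\cO[K^q\times C_q]$-module on which $K'$ acts trivially, and put $W_2=\Ind_{I_q}^{K_q}W_1$. Then $z_q^c$, acting through $W_1$, kills $H^i(\Sh_K,W_2)$ for $i\ne d$. It also kills the kernels and cokernels of
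\begin{equation}\label{eq:zigzag}
H^d(\Sh_K,W_2)\longrightarrow\Hom_K(\widetilde H_d,W_2)\longleftarrow\Hom_K(P,W_2)\longleftarrow\Hom_K(P^\sharp,W_2).
\end{equation}
For the last map we restrict to a linked local factor.
\end{cor}

\begin{proof}
By Shapiro's lemma we may replace $\widetilde H_t$, $P$ and $P^\sharp$ by their $J_q$-coinvariants, and $W_2$ by $W_1$. Proposition~\ref{prop:vanish} then shows that $z_q^c$ kills $\widetilde H_t$ for $t\ne d$. The spectral sequence $\Ext^s(\widetilde H_t,W_1)\Rightarrow H^{s+t}(\Sh_K,W_2)$ gives the assertion for $i<d$ and for the first map. Duality gives it for $i>d$.

The duality spectral sequence $\Ext^s_\Lambda(\widetilde H_t,\Lambda)\Rightarrow\widetilde H_{2d-s-t}$ of \cite{CE12} shows that $z_q^c$ kills the kernel of the edge map $\widetilde H_d\to\Hom_\Lambda(\widetilde H_d,\Lambda)$. The target is torsion-free, so $z_q^c$ kills the torsion submodule of $\widetilde H_d$. This treats the second map.

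For the last map, regard $\tau$ as an element of $\Gamma$ through a place above some $\fq\mid q$. By Theorem~\ref{thm:galois}, $D(\tau)$ acts on the $J_q$-invariants of the generic part of each $H_j$ as
\[
\prod_{i\ne j}\bigl(1-[(\mathbf e_{\fq,i}-\mathbf e_{\fq,j})(\delta)]\bigr).
\]
The same holds on $P_{J_q}$, because by \eqref{eq:approx} the difference of the two operators has rank zero. This element divides $z_q$, and we conclude by Corollary~\ref{cor:sharp}.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\subsection{Categorical preliminaries}

For an abelian category $\cC$, let $\cC^*$ be the category of sequences $(M_\nu)_{\nu\ge1}$ in $\cC$, modulo those that are eventually zero. This is a variant of Scholze's use of ultraproducts in patching \cite{Sch18}. Put $\widehat\cC=\Ind\Pro\cC^*$. We use this for the categories $\cC_\cA$ and $\cC_E$ of smooth $\cA$-modules and smooth $\cO[\Gal_E]$-modules, with a sufficiently large bound on cardinality.

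\begin{lm}\label{lm:cat}
Let $X\in D^b(\widehat\cC_\cA)$ and $C\in D^b(\cC_E^*)$, and let $\alpha:X\cong C$ be an isomorphism in $D^b(\widehat\cC_E)$. Then $X$ comes from $D^b(\cC_\cA^*)$, and $\alpha$ comes from $D^b(\cC_E^*)$.
\end{lm}

\begin{proof}
For an abelian category $\cC$, the functor $D^b(\cC)\to D^b(\Ind\cC)$ is fully faithful. Its essential image consists of the complexes with cohomology in $\cC$ \cite[Theorem~15.3.1]{KS06}. The dual statement holds for $\Pro\cC$. An ind-object $(X_j)$ lies in $\cC$ if and only if, for some $j\le j'$, the image of $X_j\to X_{j'}$ maps isomorphically to it. Faithful exact functors reflect this condition and its dual. Apply this to the forgetful functor and the cohomology objects of $X$, first for $\Ind$ and then for $\Pro$.
\end{proof}

\subsection{Resolving the coefficients}

Fix $m$, and put $\overline W=W/\varpi^m$ and $S_M=(\cO/\varpi^m)[x]/(x^M)$. Let $q$ be an auxiliary prime whose depth is large relative to $M$. Define a character $\chi_q:C_q\to S_M^\times$ by
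\[
\chi_q(\mathbf e_{\fq,i}(\delta))=(1+x)^i,\qquad 1\le i\le n,\quad\fq\mid q .
\]
In Case O the remaining weights are the negatives of these $n$. Then $\chi_q(z_q)$ is the image of a power series in $x$ that does not depend on $q$ and is nonzero modulo $\varpi$. So it divides a power of $x$ whose exponent does not depend on $q$ or $M$.

Let $\mathcal I^0_{q,M}=\Ind_{I_q}^{K_q}\chi_q$. Its reduction modulo $x$ contains the constant functions. Take their preimage $\mathcal J$ in $\mathcal I^0_{q,M+1}$, and put $\mathcal I^1_{q,M}=\mathcal J/x^M\mathcal J$. Both $\mathcal I^0_{q,M}$ and $\mathcal I^1_{q,M}$ are free over $S_M$. There are maps between them in both directions whose composites are multiplication by $x$. The sequence
\begin{equation}\label{eq:res}
0\longrightarrow\mathcal I^0_{q,M}\xrightarrow{\ x\ }\mathcal I^1_{q,M}\longrightarrow\cO/\varpi^m\longrightarrow0
\end{equation}
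is exact except on the left, where the kernel is killed by the transition from $M$ to $M-1$. The same holds after tensoring with any $\cO/\varpi^m$-module.

Put $r=2d+2$. For every $\nu$, choose a set $Q_\nu=\{q_{1,\nu},\dots,q_{r,\nu}\}$ of auxiliary primes of depth $\nu$. Let $K_\nu\subset K^\ell$ be obtained by passing to the first congruence subgroup at each prime of $Q_\nu$. For $\epsilon\in\{0,1\}^r$, consider the pro-system in $M$ of sequences in $\nu$ of finite $K$-modules
\[
\cW^\epsilon=\Bigl(\overline W\otimes\bigotimes_{i=1}^r\mathcal I^{\epsilon_i}_{q_{i,\nu},M}\Bigr)_{\nu,M}.
\]
For fixed $M$, the terms are defined for large $\nu$. Let $x_i$ be the endomorphism $x$ of the $i$-th factor. Then $x_1,\dots,x_r$ is a regular sequence on the pro-object $\cW^\epsilon$. By \eqref{eq:res}, the total complex of the cube $(\cW^\epsilon)_\epsilon$, placed in degrees $[-r,0]$, is a resolution of $\overline W$.

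\subsection{The \v Cech complex}

Represent the cohomology of the whole Shimura tower, with coefficients in $L/\cO$, by a bounded below complex $\mathcal E$ of injective smooth $G(\mathbb A_{F,f})\times\Gal_E$-modules. For a finite $K/K_\nu$-module $W'$ with Pontryagin dual $W'^\vee$, put
\[
C(W')=\bigl(\tau_{\le2d}\Hom_K(W'^\vee,\mathcal E)\bigr)_\fm .
\]
The localization uses the Hecke operators away from $Q_\nu$. This is an additive functor to complexes in $\cC_E$, and it computes $\RG(\Sh_K,W')_\fm$. For $W'=\overline W$ and large $\nu$, omitting the primes of $Q_\nu$ does not change the localization. The resolution of $\overline W$ gives
\begin{equation}\label{eq:tot}
C(\overline W)\cong\Tot_\epsilon C(\cW^\epsilon)\quad\text{in }D^b(\widehat\cC_E).
\end{equation}

For an object or complex $Z$ with commuting endomorphisms $x_1,\dots,x_r$, let
\[
\check C(Z)=\Bigl[\bigoplus_iZ[x_i^{-1}]\to\bigoplus_{i<j}Z[x_i^{-1}x_j^{-1}]\to\cdots\Bigr],
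\]
starting in degree $0$. The localizations are formed as ind-objects. The fiber of $C(\cW^\epsilon)\to\check C(C(\cW^\epsilon))$ is the colimit over $k$ of the Koszul complexes for $x_1^k,\dots,x_r^k$. By regularity, it is the colimit of the complexes $C(\cW^\epsilon/(x_1^k,\dots,x_r^k))[-r]$. So it lies in degrees $\ge r=2d+2$, and
\begin{equation}\label{eq:hartogs}
C(\cW^\epsilon)\cong\tau_{\le2d}\,\check C(C(\cW^\epsilon)).
\end{equation}

Now apply Corollary~\ref{cor:compare} at the prime $q_{i,\nu}$. For $\epsilon_i=0$, a power of $x_i$ that does not depend on $\nu$ or $M$ kills the cohomology of $C(\cW^\epsilon)$ outside degree $d$. It also kills the kernels and cokernels in \eqref{eq:zigzag}. The same holds for $\epsilon_i=1$, with one more factor of $x_i$. Every term of the \v Cech complex has some $x_i$ inverted. So truncation and \eqref{eq:zigzag} give a chain of quasi-isomorphisms, natural in $\epsilon$, between $\check C(C(\cW^\epsilon))$ and $\check C(\Hom_K(P(K_\nu)_\fm,\cW^\epsilon))[-d]$. Together with \eqref{eq:tot} and \eqref{eq:hartogs}, this gives
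\begin{equation}\label{eq:main}
C(\overline W)\cong\Tot_\epsilon\,\tau_{\le2d}\Bigl(\check C\bigl(\Hom_K(P(K_\nu)_\fm,\cW^\epsilon)\bigr)[-d]\Bigr).
\end{equation}

\subsection{End of the proof}

\begin{proof}[Proof of \textup{Theorem~\ref{thmA}}]
Since $\fm$ lies in the support, \eqref{eq:main} shows that $P(K_\nu)_\fm\ne0$ for infinitely many $\nu$. The determinant over $T$ then gives a semisimple representation $\bar\rho_\fm$ attached to $\fm$. It does not depend on $\nu$, by the Chebotarev density theorem. Letting $\nu$ vary, we see from Theorem~\ref{thm:galois} that it is unramified above every prime $p\ne\ell$ at which $K$ is hyperspecial.

Suppose that $\bar\rho_\fm$ is linked. By the last map of \eqref{eq:zigzag}, we may replace $P$ by $P^\sharp$ in \eqref{eq:main}. By Corollary~\ref{cor:sharp}, the functor $\Hom_K(P^\sharp(K_\nu)_\fm,-)$ takes finite $K$-modules to finite smooth $\cA$-modules. So the right side of \eqref{eq:main} becomes a bounded complex $X$ in $\widehat\cC_\cA$. By Lemma~\ref{lm:cat}, for large $\nu$ we obtain $X_\nu\in D^b(\cC_\cA)$ and an isomorphism
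\[
\alpha_\nu:X_\nu\cong\RG(\Sh_K,\overline W)_\fm\quad\text{in }D^b(\cC_E).
\]
A given good prime lies outside $Q_\nu$ for large $\nu$, and all the maps above commute with the Hecke operators at that prime. On $P^\sharp$ these operators are the coefficients of the characteristic polynomials of Frobenius. Hence the same holds on the cohomology of $X_\nu$.

We next remove the dependence on the choices. Let $(Q_\nu)$ and $(Q'_\nu)$ be termwise disjoint choices. Carry out the construction with the $2r$ primes $Q_\nu\cup Q'_\nu$. Project the \v Cech complex onto the terms that involve only the variables of $Q_\nu$, apply the augmentations \eqref{eq:res} at $Q'_\nu$, and change the level of $P^\sharp$. These maps connect the new complex to $X$. They are $\cA$-linear and compatible with the identifications with $C(\overline W)$, so they are quasi-isomorphisms. The same applies to $(Q'_\nu)$. Comparing through a third choice, we find that any two choices give isomorphic pairs $(X_\nu,\alpha_\nu)$ for large $\nu$. Applying this to reindexings of $(Q_\nu)$ shows that the isomorphism class of $(X_\nu,\alpha_\nu)$ is eventually constant.

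The construction is functorial in $\overline W$. So the reduction maps $W/\varpi^{m+1}\to W/\varpi^m$ lift to maps between these eventual pairs. This gives the required tower.

It remains to verify the two cases. In case (1) the linking condition is empty. In case (2), choose $g$ in an inertia group of $\Q$ at $p_0$ that generates its tame quotient. Then $g\in\Gal_{F_0}$, and it permutes $\Phi$ in a single cycle of length $f=[F:\Q]$. The element $s_\sigma^{-1}g^fs_\sigma$ lies in an inertia group of $F_1$ above $p_0$, so $\bar\rho_\fm$ is trivial on it.
\end{proof}

\section{Applications}\label{s:appl}

\subsection{A sheaf on the stack of Langlands parameters}\label{ss:sheaf}

We use the presentation of $\mathfrak X$ by free groups, as in \cite[\S2.2]{Zhu} and \cite[\S X.3]{FS}, treating $\Gamma$ as an abstract group. Consider the algebra
\[
\mathcal R=\colim_{\mathrm F_k\to\Gamma}\cO[\hG^k]
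\]
in the $\infty$-category $\Ind\operatorname{Perf}(B\hG)$. A sheaf on $\mathfrak X$ is an $\mathcal R$-module in this category. We put $\cV_\mu=\mathcal R\otimes V_\mu$ and $\RG(\mathfrak X,-)=\mathrm R\Hom(\mathcal R,-)$.

\begin{proof}[Proof of \textup{Theorem~\ref{thmB}}]
The unit object is compact, so
\[
\widetilde\cA:=\mathrm R\End(\cV_\mu)=\colim_{\mathrm F_k\to\Gamma}\RG\bigl(\hG,\cO[\hG^k]\otimes\End V_\mu\bigr).
\]
The representations in this formula have good filtrations, so each term is concentrated in degree $0$. Thus $\widetilde\cA$ is connective, and $H^0(\widetilde\cA)=\cA$.

Let $X$ be the homotopy limit of the tower of Theorem~\ref{thmA} in the derived category of $\cA$-modules. Its underlying complex is $\RG(\Sh_K,W)_\fm$. Regard $X$ as an $\widetilde\cA$-module, and put
\[
\mathfrak A=\cV_\mu^\vee\otimes^{\mathrm L}_{\widetilde\cA}X .
\]
Since $\cV_\mu^\vee$ is compact,
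\[
\RG(\mathfrak X,\mathfrak A\otimes\cV_\mu)=\mathrm R\Hom(\cV_\mu^\vee,\mathfrak A)=\widetilde\cA\otimes^{\mathrm L}_{\widetilde\cA}X=X
\]
as $\widetilde\cA$-modules. The group $\Gal_E$ acts on both sides through $\widetilde\cA$.
\end{proof}

\subsection{The plectic action}

\begin{proof}[Proof of \textup{Theorem~\ref{thmC}}]
The plectic Galois group is the group of bijections of $\Gal_\Q$ that commute with right translation by $\Gal_F$. It acts on $\Gal_\Q/\Gamma=\Hom(F_1,\overline\Q)$. The subgroup $\Gal_E^{\rm pl}$ is the stabilizer of the subset $\Sigma$ with its labels $V_\sigma$. In Case U this uses that the conjugate $(0^{n-a},(-1)^a)$ of the cocharacter $(1^a,0^{n-a})$ is never of the same form when $a>0$.

Restriction to the preimage of $\Sigma$ in $\Gal_\Q$ therefore gives a continuous homomorphism
\[
\Gal_E^{\rm pl}\longrightarrow\Gamma^\Sigma\rtimes\mathfrak S=\Pi ,
\]
which extends the homomorphism $\Gal_E\to\Pi$ of \S\ref{ss:exc}. Restricting the tower of Theorem~\ref{thmA} along $\Gal_E^{\rm pl}\to\Pi\to\cA^\times$ proves the first assertion. For the second, take the direct sum over the finitely many maximal ideals $\fm$ in the support.
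\end{proof}

\end{document}
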